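# The Lefschetz conjecture for complete intersections holds up to constant factors

Claude

*Autonomous unpublished manuscript*

**Abstract.** Graded Artinian complete intersections in characteristic zero are conjectured to have the strong Lefschetz property. For $n$ forms of degree $d$, the conjecture predicts that a general linear form $\ell$ is injective on $A_k$ for $k<n(d-1)/2$. The best known range was $k\le 3(d-1)/2$, which does not grow with $n$. We prove injectivity for $k\le n(d-1)/9$, together with the corresponding statement for all powers of $\ell$. For complete intersections of arbitrary degrees, we also prove that $\dim A/\ell^rA$ is at most twice its conjectured value for every $r$.

## 1. Introduction

Let $F$ be a field of characteristic zero and let
$$A=F[x_1,\dots,x_n]/(f_1,\dots,f_n),$$
where $f_1,\dots,f_n$ is a regular sequence of forms of degrees $d_1,\dots,d_n\ge2$. Put
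$$h_e=\dim A_e,\qquad H(t)=\sum_e h_et^e=\prod_{i=1}^n\frac{1-t^{d_i}}{1-t},\qquad s=\sum_i(d_i-1),\qquad D=\dim A .$$
Let $\sigma_r$ be the sum of the $r$ largest of the numbers $h_0,h_1,\dots$.

A conjecture going back to Reid, Roberts and Roitman [RRR] says that $A$ has the *strong Lefschetz property*: for a general linear form $\ell$, every map $\ell^r:A_k\to A_{k+r}$ has maximal rank. The case $r=1$ is the *weak Lefschetz property*. The strong property is equivalent to each of the following statements.

- **(L1)** The map $\ell^r:A_k\to A_{k+r}$ is injective whenever $2k+r\le s$.
- **(L2)** For every $r$, equality holds in the elementary inequality $\dim A/\ell^rA\ge\sigma_r$.

### Previous results

The conjecture holds for monomial complete intersections [St, W], hence for general ones. It also holds for various special families, such as complete intersections with a binomial Macaulay dual generator (Shibata [Sh], Di Gennaro and Miró-Roig [DM]). Harima, Migliore, Nagel and Watanabe [HMNW] proved the strong property for $n=2$ and the weak property for $n=3$.

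For arbitrary forms of a common degree $d$ in $n\ge4$ variables, injectivity of $\ell:A_k\to A_{k+1}$ was known in the following ranges:

- $k\le d-1$ (Alzati and Re [AR]);
- $k<d-1+\lceil d/(n-1)\rceil$ (Beorchia and Miró-Roig [BM]);
- $k\le 3(d-1)/2$ for $n\ge5$ (Boij, Migliore, Miró-Roig and Nagel [BMMN2], October 2026), and essentially the same range for $n=4$ [BMMN1].

The full weak property is also known in a few cases with small $n$ and $d$ [AR, BMMN1]. For higher powers, Bricalli and Favale [BF] proved that $\ell^r$ is injective on $A_1$ when $d=2$, $r\le4$ and $n\ge r+2$.

None of these ranges grows with $n$. As $n\to\infty$, they cover a vanishing fraction of the conjecture.

### New results

We prove both (L1) and (L2) up to absolute constants.

**Theorem A.** *Let $d=\min_i d_i$ and let $\ell$ be general. Then $\ell^r:A_k\to A_{k+r}$ is injective whenever*
$$2k+r-1\le \tfrac29\,n(d-1).$$
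*In particular, if all $d_i$ are equal, then $\ell:A_k\to A_{k+1}$ is injective for every $k\le s/9$. Dually, $\ell:A_{k-1}\to A_k$ is then surjective for every $k\ge 8s/9$.*

This applies, for example, to the Jacobian ring of every smooth projective hypersurface. The bound $n(d-1)/9$ exceeds that of [BMMN2] as soon as $n\ge14$, and it has the conjectured order of magnitude in both $n$ and $d$.

The second theorem concerns all degrees, including the middle ones.

**Theorem B.** *Let the degrees $d_i$ be arbitrary, let $\ell$ be general, and let $r\ge1$. Then:*

*(a) $\ \sigma_r\le\dim A/\ell^rA\le\sigma_{2r}\le2\sigma_r$.*

*(b) For $0\le k\le s$,*
$$\dim\ker(\ell^r:A_k\to A_{k+r})\le h_k\cdot\frac{h_k+\dots+h_{k+r-1}}{h_k+\dots+h_s}.$$

By (b) and duality, in every degree the rank of $\ell:A_k\to A_{k+1}$ is at least
$$(1-2\sigma_1/D)\min(h_k,h_{k+1}).$$
For forms of a fixed degree $d$, the local limit theorem gives $\sigma_1/D\sim\sqrt{6/(\pi n(d^2-1))}$ as $n\to\infty$. So $\ell$ has asymptotically maximal rank in all degrees at once.

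For small $k$, part (b) gives exact injectivity for almost half of the conjectured powers.

**Corollary C.** *Let $n\ge2$, let all $d_i=d$, and let $k\ge1$. For general $\ell$, the map $\ell^r$ is injective on $A_k$ whenever*
$$k+r-1\le s/2-(d-1)\sqrt{kn\log n}.$$

The conjecture itself remains open. Section 6 shows that, for equal degrees, improving the constant $1/9$ to $1/2-o(1)$ would already prove it. That section also improves $1/9$ to $0.227$ for quadrics, using the recent preprint [O]. Theorems A and B and Corollary C do not depend on [O].

### Method

Suppose that the generic linear form kills an element $a$ of degree $k$. We differentiate $a$ to all orders with respect to the coefficients of $\ell$. The ideals generated by these derivatives give a standard graded algebra whose dimension as a vector space is at most $D$. An $\mathfrak{sl}_2$ argument shows that this algebra grows twice as fast as $A$ does from degree $k$ onward. An entropy inequality shows that this is impossible when $k$ is small.

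Differentiating with respect to a generic hyperplane is a classical idea. It underlies the Grauert–Mülich theorem and the socle lemma of Huneke and Ulrich [HU], and it is used in [AR, BF]. The matrices in Section 2 come from the Clifford algebra construction of Ulrich modules [BH, HUB]. The idea of comparing a regular sequence with pure powers through commuting linear forms with noncommutative coefficients is also the basis of [O].

### Conventions

Let $K=F(u_1,\dots,u_n)$. The rank of a power of a general linear form on $A_k$ equals the rank of the same power of
$$\ell=u_1x_1+\dots+u_nx_n$$
on $A_k\otimes_FK$. These ranks are unchanged by extending $F$, so we assume that $F$ is algebraically closed.

In Sections 2–4 we write $A$ for $A\otimes_FK$, we let $\ell$ be this generic form, and we take dimensions over $K$. The derivations $\partial_\nu=\partial/\partial u_\nu$ act on $A$ through the factor $K$. They preserve degrees, commute with multiplication by each $x_i$, and satisfy
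$$[\partial_\nu,\ell]=x_\nu. \tag{1}$$
Logarithms are natural unless a base is shown.

## 2. Growth of ideals in a complete intersection

Let $C=K[y_1,\dots,y_n]/(y_1^{d_1},\dots,y_n^{d_n})$. It has the same Hilbert function as $A$. We use two classical facts about $C$.

- The form $y_1+\dots+y_n$ is a strong Lefschetz element of $C$ [St, W]. Hence the kernel of its $m$-th power has dimension $\sigma_m$.
- A product of chains has the normalized matching property [An, Chapter 4]. Equivalently, for every monomial ideal $M\subseteq C$, the ratio $\dim M_e/h_e$ is nondecreasing for $0\le e\le s$.

**Lemma 2.1.** *There are an integer $N\ge1$ and commuting $N\times N$ matrices $Y_1,\dots,Y_n$ of linear forms in $x_1,\dots,x_n$ with the following property. When $y_i$ acts as $Y_i$, the space $A^{\oplus N}$ is a graded $C$-module isomorphic to $C^{\oplus N}$.*

*Proof.* Any form $f$ of degree $d$ over $F$ can be written as $f=\lambda_1^d+\dots+\lambda_m^d$ with linear forms $\lambda_a$. Let $\zeta$ be a primitive $d$-th root of unity. On the vector space with basis $e_v$, $v\in(\mathbb Z/d)^m$, define
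$$T_ae_v=\zeta^{v_1+\dots+v_{a-1}}e_{v+\varepsilon_a},$$
where $\varepsilon_a$ is the $a$-th unit vector. Then $T_a^d=1$, and $T_bT_a=\zeta T_aT_b$ for $a<b$. By the $q$-binomial theorem, $QP=\zeta PQ$ implies $(P+Q)^d=P^d+Q^d$. Induction on $m$ gives
$$\Big(\sum_a\lambda_aT_a\Big)^d=f\cdot\mathrm{Id}.$$

Apply this to each $f_i$, and let the resulting matrices act on different factors of a tensor product. We obtain commuting matrices $Y_i$ of linear forms, of some size $N$, with $Y_i^{d_i}=f_i\cdot \mathrm{Id}$.

These matrices make $K[x]^{\oplus N}$ a graded module over the polynomial ring $K[y]$. It is finitely generated, because $K[x]$ is finite over $K[f_1,\dots,f_n]$. The sequence $y_1^{d_1},\dots,y_n^{d_n}$ is regular on it, so it is free by the Auslander–Buchsbaum formula. Its Hilbert series is $N/(1-t)^n$, so it has a basis of $N$ elements of degree zero. Reducing modulo the elements $y_i^{d_i}$ proves the lemma. ∎

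**Proposition 2.2.**

*(a) For every homogeneous ideal $J\subseteq A$, the ratio $\dim J_e/h_e$ is nondecreasing for $0\le e\le s$.*

*(b) Let $L=Y_1+\dots+Y_n$. The kernel of $L^m$ on $A^{\oplus N}$ has dimension $N\sigma_m$.*

*Proof.* The subspace $J^{\oplus N}$ is a graded $C$-submodule of $A^{\oplus N}\cong C^{\oplus N}$. Its initial submodule, for any monomial order, has the same Hilbert function and is a direct sum of $N$ monomial ideals of $C$. So (a) follows from normalized matching. Part (b) follows from the strong Lefschetz property of $C$. ∎

## 3. The weight filtration and the proof of Theorem B

Choose a homogeneous Jordan basis for $\ell$ on $A$. It is a union of *strings* $v,\ell v,\dots,\ell^{\beta-\alpha}v$, where $\deg v=\alpha$ and $\ell^{\beta-\alpha+1}v=0$. Such a string occupies the interval of degrees $[\alpha,\beta]$. Give its member of degree $e$ the *weight* $\alpha+\beta-2e$. Let $W_w$ be the span of the basis vectors of weight at most $w$.

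Multiplication by $\ell$ lowers weights by two. Because $\ell$ is generic, every linear form lowers them by at least one.

**Lemma 3.1.** *For all $\nu$ and $w$, we have $x_\nu W_w\subseteq W_{w-1}$.*

*Proof.* Let $\partial'_\nu$ be the operator on $A$ that applies $\partial/\partial u_\nu$ to the coordinates of a vector in the Jordan basis. It commutes with $\ell$, because the matrix of $\ell$ in this basis is constant. The difference $B=\partial_\nu-\partial'_\nu$ is $K$-linear, and (1) gives $x_\nu=[B,\ell]$. Also $x_\nu$ commutes with $\ell$. Hence, in $\operatorname{End}_K(A)$,
$$x_\nu\in\ker(\operatorname{ad}\ell)\cap\operatorname{im}(\operatorname{ad}\ell).$$

The strings make $A$ an $\mathfrak{sl}_2$-module with the weights above and with lowering operator $\ell$. So $\operatorname{End}_K(A)$ is an $\mathfrak{sl}_2$-module with lowering operator $\operatorname{ad}\ell$. In an irreducible summand of highest weight $m$, the kernel of the lowering operator is the line of weight $-m$. This line lies in the image only if $m\ge1$. Therefore $x_\nu$ is a sum of endomorphisms of weights at most $-1$. ∎

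**Proof of Theorem B(a).** Only the middle inequality needs proof. A string of length $b$ has weights $b-1,b-3,\dots,1-b$. Exactly $\min(b,r)$ of these lie in $[-r,r-1]$, and the string contributes $\min(b,r)$ to $\dim A/\ell^rA$. Thus
$$\dim A/\ell^rA=\dim W_{r-1}-\dim W_{-r-1}.$$
The entries of $L$ are linear forms. By Lemma 3.1, $L^{2r}$ therefore maps $W_{r-1}^{\oplus N}$ into $W_{-r-1}^{\oplus N}$. So its kernel has dimension at least $N\dim A/\ell^rA$. By Proposition 2.2(b), this kernel has dimension $N\sigma_{2r}$. ∎

**Lemma 3.2.** *Let $U=\ker(\ell^r:A_k\to A_{k+r})$. The ideal generated by $U$ satisfies*
$$\dim UA\le h_k+\dots+h_{k+r-1}.$$

*Proof.* Put $b=k+r-1$. The kernel of $\ell^r$ is spanned by the last $r$ members of each string, or by the whole string if it is shorter. These vectors have weight at most $r-1$, so $U\subseteq W_{r-1}$. By Lemma 3.1,
$$(UA)_e\subseteq A_e\cap\ker\ell^r\cap W_{b-e}\qquad(e\ge k).$$
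The right side is spanned by Jordan basis vectors. The member of degree $e$ of a string $[\alpha,\beta]$ occurs among them exactly when
$$\max(\alpha,\ k,\ \beta-r+1,\ \alpha+\beta-b)\le e\le\beta .$$
The number of such $e$ is
$$\max\{0,\ \min(\beta-\alpha+1,\ \beta-k+1,\ r,\ b-\alpha+1)\}.$$
This is the number of integers in $[\alpha,\beta]\cap[k,b]$. Summing over all strings gives $h_k+\dots+h_b$. ∎

**Proof of Theorem B(b).** Proposition 2.2(a) gives
$$\dim UA\ge\frac{\dim U}{h_k}\,(h_k+\dots+h_s).$$
Combine this with Lemma 3.2. ∎

**Proof of Corollary C.** The numbers $h_e/D$ form the distribution of a sum of $n$ independent random variables, each uniform on $\{0,\dots,d-1\}$. Hoeffding's inequality gives
$$\sum_{e\le s/2-z}h_e\le D\exp\!\Big(-\frac{2z^2}{n(d-1)^2}\Big)\qquad(z\ge0).$$
So the hypothesis implies $h_k+\dots+h_{k+r-1}\le Dn^{-2k}$. Moreover $h_k\le n^k$, and $h_k+\dots+h_s>D/2$ because $k\le s/2$. By Theorem B(b), the kernel has dimension less than $2n^{-k}\le1$. ∎

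## 4. Differentiating a kernel element

When the degrees $d_i$ are large, Theorem B(b) still allows small nonzero kernels in the range of Theorem A. The next theorem excludes them. For $0<t<1$ put
$$\mu(t)=\frac{tH'(t)}{H(t)},\qquad c(t)=-\frac{(1-t)\log(1-t)}{t}>0 .$$

**Theorem 4.1.** *If $\ell:A_k\to A_{k+1}$ is not injective, then for every $0<t<1$,*
$$k\,\big(c(t)-\log t\big)\ \ge\ c(t)\mu(t)-\log H(t)+\tfrac12\log D .$$

For the proof, fix $0\ne a\in A_k$ with $\ell a=0$.

### 4.1. An auxiliary algebra

Let $S=K[\xi_1,\dots,\xi_n,x_1,\dots,x_n]$. Write $S_{i,j}$ for its part of degree $i$ in $\xi$ and degree $j$ in $x$. Define a $K[x]$-linear map
$$\Phi:S\to A,\qquad \Phi\Big(\sum_\gamma p_\gamma(x)\,\xi^\gamma\Big)=\sum_\gamma p_\gamma(x)\,\partial^\gamma a .$$
It sends $S_{i,j}$ into $A_{k+j}$. Let $J^{(i)}$ be the image of the polynomials of $\xi$-degree at most $i$, and put $J^{(i)}=0$ for $i<0$. The $J^{(i)}$ form an increasing sequence of homogeneous ideals of $A$. Define
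$$\mathfrak b_{i,j}=\{p\in S_{i,j}:\Phi(p)\in J^{(i-1)}\},\qquad \mathfrak b=\bigoplus_{i,j}\mathfrak b_{i,j},\qquad g(i,j)=\dim S_{i,j}/\mathfrak b_{i,j}.$$
By construction,
$$g(i,j)=\dim J^{(i)}_{k+j}-\dim J^{(i-1)}_{k+j},\qquad g(0,0)=1,\qquad\sum_{i,j}g(i,j)\le D. \tag{2}$$

**Lemma 4.2.** *The space $\mathfrak b$ is an ideal of $S$, and $g(i,j)\ge g(j,i)$ whenever $i\ge j$.*

*Proof.* The space $\mathfrak b$ is stable under multiplication by the $x_\nu$, because each $J^{(i)}$ is an ideal. For $p\in S$, let $\partial_\nu p$ be obtained by differentiating the coefficients of $p$ with respect to $u_\nu$. Then
$$\partial_\nu\Phi(p)=\Phi(\xi_\nu p)+\Phi(\partial_\nu p).$$
In particular $\partial_\nu J^{(i-1)}\subseteq J^{(i)}$. If $p\in\mathfrak b_{i,j}$, then both $\partial_\nu\Phi(p)$ and $\Phi(\partial_\nu p)$ lie in $J^{(i)}$. Hence $\xi_\nu p\in\mathfrak b_{i+1,j}$, and $\mathfrak b$ is an ideal.

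Now let $E=\sum_\nu x_\nu\,\partial/\partial\xi_\nu$, a $K$-linear operator on $S$. Applying $\partial^\gamma$ to $\ell a=0$ gives
$$\ell\,\partial^\gamma a+\sum_\nu\gamma_\nu x_\nu\,\partial^{\gamma-\varepsilon_\nu}a=0 .$$
Thus $\ell\,\Phi(p)=-\Phi(Ep)$ for every $p\in S$. This shows first that $\ell J^{(i)}\subseteq J^{(i-1)}$ for all $i$. It then shows, for $p\in\mathfrak b_{i,j}$, that
$$\Phi(Ep)\in\ell J^{(i-1)}\subseteq J^{(i-2)}.$$
Hence $E\mathfrak b\subseteq\mathfrak b$.

The operators $E$ and $\sum_\nu\xi_\nu\,\partial/\partial x_\nu$ generate an action of $\mathfrak{sl}_2$ on each total degree of $S$, in which $S_{i,j}$ has weight $j-i$. So $E^{i-j}:S_{i,j}\to S_{j,i}$ is bijective for $i\ge j$. It induces a surjection $S_{i,j}/\mathfrak b_{i,j}\to S_{j,i}/\mathfrak b_{j,i}$. ∎

### 4.2. A lower bound for its growth

Let
$$Z(t)=\sum_{i,j}g(i,j)\,t^{i+j}.$$
This is the Hilbert series of the standard graded Artinian algebra $S/\mathfrak b$.

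**Lemma 4.3.** *For $0<t<1$, we have $\ tZ'(t)/Z(t)\ge2(\mu(t)-k)$.*

*Proof.* Write $\mu=\mu(t)$, so that $\sum_e(e-\mu)h_et^e=0$. Let $J$ be a homogeneous ideal of $A$, and put $\rho_e=\dim J_e/h_e$ and $\rho=\rho_{\lfloor\mu\rfloor}$. By Proposition 2.2(a),
$$\sum_e(e-\mu)\dim J_e\;t^e=\sum_{e=0}^s(e-\mu)(\rho_e-\rho)h_et^e\ge0 .$$

Apply this to $J=J^{(m)}$, multiply by $(1-t)t^{m-k}$, and sum over $m\ge0$. Using (2) and $\sum_{m\ge i}(1-t)t^m=t^i$, we get
$$\sum_{i,j}(k+j-\mu)\,g(i,j)\,t^{i+j}\ge0 .$$
Pairing $(i,j)$ with $(j,i)$ and using Lemma 4.2, we also get
$$\sum_{i,j}(i-j)\,g(i,j)\,t^{i+j}\ge0 .$$
Adding twice the first sum to the second gives $tZ'(t)-2(\mu-k)Z(t)\ge0$. ∎

### 4.3. An upper bound for its growth

For an integer $b\ge1$, put $[b]_t=1+t+\dots+t^{b-1}$ and
$$\mu_b(t)=\frac{1}{[b]_t}\sum_{e=0}^{b-1}e\,t^e=\frac t{1-t}-\frac{b\,t^b}{1-t^b}.$$

The next lemma is a generating-function analogue of Macaulay's growth bound. Its proof follows the familiar entropy proof of the edge-isoperimetric inequality for the cube.

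**Lemma 4.4.** *The Hilbert series $Z$ of any nonzero standard graded Artinian algebra satisfies*
$$\log Z(t)\ge c(t)\,\frac{tZ'(t)}{Z(t)}\qquad(0<t<1).$$

*Proof.* First let $Z=[b]_t$, and put $z=t^b$. Direct substitution gives
$$\log[b]_t-c(t)\mu_b(t)=\frac z{1-z}\big(b\,c(t)-c(z)\big).$$
Now $c(z)=(1-z)\sum_{m\ge0}z^m/(m+1)$. Since $z\le t$ and $1-z\le b(1-t)$, we have $c(z)\le b\,c(t)$. Therefore
$$\log[b]_t\ge c(t)\mu_b(t). \tag{3}$$

In general, passing to an initial ideal gives $Z(t)=\sum_{\gamma\in\Delta}t^{|\gamma|}$, where $\Delta\subset\mathbb N^m$ is finite, nonempty and closed under decreasing coordinates. Let $X=(X_1,\dots,X_m)$ be the random element of $\Delta$ with $\Pr(X=\gamma)=t^{|\gamma|}/Z(t)$. Its mean degree and Shannon entropy are
$$\mathbb E|X|=\frac{tZ'(t)}{Z(t)},\qquad \operatorname{Ent}(X)=\log Z(t)-\mathbb E|X|\log t .$$

Condition on the values of all coordinates except $X_\nu$. Then $X_\nu$ is distributed on some interval $\{0,\dots,b-1\}$, with probabilities proportional to $t^e$. This distribution has mean $\mu_b(t)$. By (3), its entropy satisfies
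$$\log[b]_t-\mu_b(t)\log t\ \ge\ \big(c(t)-\log t\big)\mu_b(t).$$
By the chain rule, and because conditioning does not increase entropy,
$$\operatorname{Ent}(X)\ge\sum_\nu\operatorname{Ent}\big(X_\nu\mid (X_\lambda)_{\lambda\ne\nu}\big)\ge\big(c(t)-\log t\big)\,\mathbb E|X| .$$
Cancelling $-\mathbb E|X|\log t$ from both sides proves the lemma. ∎

### 4.4. Proof of Theorem 4.1

Lemmas 4.3 and 4.4 give
$$\log Z(t)\ge2c(t)\big(\mu(t)-k\big).$$
Integrating Lemma 4.3 from $t$ to $1$ against $d\tau/\tau$ gives
$$\log Z(1)-\log Z(t)\ge2\big(\log D-\log H(t)+k\log t\big).$$
By (2), $Z(1)\le D$. Adding the two inequalities, we obtain
$$\log D\ \ge\ 2c(t)\big(\mu(t)-k\big)+2\log D-2\log H(t)+2k\log t .$$
This rearranges to the assertion. ∎

## 5. Proof of Theorem A

Since $H(t)=\prod_i[d_i]_t$, the right side of Theorem 4.1 equals $\sum_i\psi(d_i)$, where
$$\psi(b)=c(t)\mu_b(t)-\log[b]_t+\tfrac12\log b .$$

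**Lemma 5.1.** *Let $d\ge2$ and $t=(d-1)/(d+2)$. For every integer $b\ge d$,*
$$\psi(b)>\tau_d:=\frac{d-1}9\big(c(t)-\log t\big).$$

*Proof.* Put
$$\Lambda=-\log(1-t)=\log\frac{d+2}3,\qquad \theta=\frac{3d}{(d-1)(t^{-d}-1)} .$$
Then
$$c(t)=\frac{3\Lambda}{d-1},\qquad c(t)\mu_d(t)=(1-\theta)\Lambda,\qquad \tau_d=\frac\Lambda3+\frac{d-1}9\log\frac{d+2}{d-1}\le\frac{\Lambda+1}3 .$$
Since $\mu_b(t)\ge\mu_d(t)$ and $\log[b]_t<\Lambda$, we have
$$\psi(b)>\tfrac12\log b-\theta\Lambda. \tag{4}$$

*The case $d\ge8$.* The inequality $\log(1+x)\ge2x/(2+x)$ for $x\ge0$ gives $\log t^{-d}\ge3-3/(2d+1)$. Since $e^3>20$ and $e^{-x}\ge1-x$, it follows that $t^{-d}\ge40(d-1)/(2d+1)$. Therefore
$$\theta\le\frac{3d(2d+1)}{(d-1)(38d-41)}\le\frac16+\frac1{2(d-1)},$$
where the last inequality is equivalent to $2d^2+17d\ge82$. By (4),
$$\psi(b)-\frac\Lambda3>\frac12\log\frac{3d}{d+2}-\frac{\log\big(1+\frac{d-1}3\big)}{2(d-1)} .$$
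The right side increases with $d$ and exceeds $0.35$ at $d=8$. Hence $\psi(b)>(\Lambda+1)/3\ge\tau_d$.

*The cases $3\le d\le7$.* Use (4) and the following values.

| $d$ | 3 | 4 | 5 | 6 | 7 |
|---|---|---|---|---|---|
| $\frac12\log d-\theta\Lambda$ is greater than | 0.39 | 0.50 | 0.59 | 0.67 | 0.73 |
| $\tau_d$ is less than | 0.38 | 0.47 | 0.54 | 0.59 | 0.64 |

*The case $d=2$.* Here $\theta=2/5$ and $\tau_2<0.26$. For $b\ge3$, inequality (4) gives $\psi(b)>0.43$. Finally,
$$\psi(2)=\tfrac35\log\tfrac43-\log\tfrac54+\tfrac12\log2>0.29 .$$
This completes the proof. ∎

**Proof of Theorem A.** If a general linear form is not injective on $A_k$, then Theorem 4.1 and Lemma 5.1 give $k>n(d-1)/9$. This proves the case $r=1$.

For the general case we work over $F$. Suppose that the $r$-th power of a general linear form is not injective on $A_k$. We must show that $2k+r-1>2n(d-1)/9$, so we may take $r\ge1$ minimal.

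For general $\ell,\ell'\in A_1$, choose nonzero $a,a'\in A_k$ with $\ell^ra=(\ell')^ra'=0$. Set
$$\omega=\sum_{i=0}^{r-1}(-1)^i\,\ell^ia\otimes(\ell')^{r-1-i}a'\ \in\ (A\otimes_FA)_{2k+r-1}.$$
By minimality of $r$, the summands are nonzero. They have distinct bidegrees, so $\omega\ne0$. The product $(\ell\otimes1+1\otimes\ell')\,\omega$ telescopes to zero.

The algebra $A\otimes_FA$ is a complete intersection of $2n$ forms of degrees at least $d$, and $\ell\otimes1+1\otimes\ell'$ is a general linear form in it. The case $r=1$ now gives $2k+r-1>2n(d-1)/9$.

The surjectivity statement follows by Gorenstein duality. ∎

## 6. Complements

### A better constant for quadrics

The preprint [O] proves the Eisenbud–Green–Harris conjecture in characteristic zero: a homogeneous ideal containing a regular sequence of degrees $d_1,\dots,d_n$ has the Hilbert function of a monomial ideal containing $x_1^{d_1},\dots,x_n^{d_n}$. We use this only in the next statement.

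**Proposition 6.1.** *Let all $d_i=2$. If a general linear form is not injective on $A_k$, then $\binom nk\ge2^{n-k}$. Consequently, for general $\ell$, the map $\ell^r$ is injective on $A_k$ whenever $2k+r-1\le0.454\,n$.*

*Proof.* Work over $K$, and take $0\ne a\in A_k$ with $\ell a=0$. The ideal $aA$ contains the socle, so $A/(0:a)$ is nonzero in degree $n-k$. By [O], this algebra has the Hilbert function of a monomial quotient in which some squarefree monomial of degree $n-k$ is nonzero. All $2^{n-k}$ divisors of that monomial are then nonzero too. Lemma 3.2 gives
$$2^{n-k}\le\dim aA\le\binom nk .$$

Let $\eta(\kappa)=-\kappa\log_2\kappa-(1-\kappa)\log_2(1-\kappa)$, so that $\binom nk\le2^{n\eta(k/n)}$. The function $\eta(\kappa)+\kappa$ increases on $[0,1/2]$ and is less than $1$ at $\kappa=0.227$. Hence $k>0.227n$. The statement for powers follows by passing to $A\otimes A$, as in Section 5. ∎

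### Only the constant separates Theorem A from the conjecture

Fix $d$. Suppose one could prove injectivity of a general linear form for $k\le(1/2-o(1))s$ as $n\to\infty$, for all complete intersections of forms of degree $d$. Then all of them would have the strong Lefschetz property.

Indeed, suppose that $A$ violates (L1). The construction in Section 5 shows that a general linear form on $A^{\otimes2}$ has a kernel in some degree $k_0\le s-1$. Tensoring $m$ such kernel elements shows that a general linear form on $A^{\otimes2m}$ has a kernel in degree $mk_0$. The socle degree of $A^{\otimes2m}$ is $2ms$. The ratio $k_0/(2s)$ is less than $1/2$ and does not depend on $m$, which gives a contradiction for large $m$.
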